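# The twisted Yu construction, integral pseudo-coefficients, and the Shimura correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a tame reductive group with anisotropic center over a $p$-adic field $F$, with $p$ odd and prime to the order of the Weyl group. We prove the local Shimura correspondence for the whole discrete series of a tame $n$-fold cover of $G(F)$, under a condition on the primes dividing $n$. The condition holds for all odd $n$ when $G$ is symplectic, orthogonal or unitary, and for all $n$ prime to $30$ when $G$ is exceptional. The correspondence is a bijection onto the discrete series of $G(F)$. It is characterized by a character identity and preserves formal degrees. The proof is local. It rests on an integrality property of pseudo-coefficients, which we obtain from the twisted Yu construction of Fintzen–Kaletha–Spice.

## 1 Introduction

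Let $G$ be a reductive group over a $p$-adic field $F$, and let $\tilde G$ be an $n$-fold central extension of $G(F)$. The local Shimura correspondence is the expected transfer of genuine representations of $\tilde G$ to representations of a linear group. It is a basic problem in the Langlands program for covers [GG18, Wei18], and its essential case is that of the discrete series.

This case was treated for covers of $\mathrm{GL}_r$ by Flicker and Kazhdan [FlK86], using the global trace formula; see [Ada03] for $\mathrm{SL}_r$. For the double cover of $\mathrm{Sp}_{2r}$ it was treated by the theta correspondence [GS12]. For other covers we know of results only for special families, such as the Iwahori-spherical representations [Sav88] and the depth-zero supercuspidal $L$-packets recently constructed by Le and Zhao [LZ26].

Our main result, Theorem 4.3.2, treats all discrete series, of any depth, supercuspidal or not. Assume that $G$ is tame with anisotropic center, that $p$ is odd and prime to the order of the Weyl group, and that $n$ is $G$-admissible (Definition 3.1). We prove that there is a unique bijection $\tilde\pi\mapsto\mathrm{Sh}(\tilde\pi)$ from the genuine discrete series of $\tilde G$ to the discrete series of $G(F)$ such that
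$$\Theta_{\tilde\pi}(\tilde\gamma^{\,n})=\Theta_{\mathrm{Sh}(\tilde\pi)}(\gamma)$$
for every elliptic regular $\gamma\in G(F)$ and every lift $\tilde\gamma$. This bijection preserves formal degrees.

For absolutely almost simple $G$, a divisor $n$ of $q-1$, where $q$ is the size of the residue field, is admissible in the following cases.

| Type | Condition on $n$ |
|---|---|
| $A_{r-1}$ | prime to $r$, and odd for outer forms |
| $B,\ C,\ D$ | odd, and prime to $3$ for triality forms |
| $G_2,\ F_4,\ E_6,\ E_7$ | prime to $6$ |
| $E_8$ | prime to $30$ |

For the Matsumoto cover of a split simply connected group, these conditions make the dual group of $\tilde G$ equal to that of $G$, so such a bijection is what [Wei18] predicts. To our knowledge it is new for every type other than $A$. We do not treat the remaining degrees, among them the double covers of symplectic groups, and we prove the character identity only on the elliptic set.

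The starting point is that, for admissible $n$, every elliptic regular element has a canonical lift to $\tilde G$. A genuine character can therefore be paired with a character of $G(F)$ over the elliptic set. We show that this pairing is an *integer*. Orthogonality and the Plancherel formula then give the bijection, much as in the last step of [DKV84] and [FlK86]. In those papers integrality comes from automorphic multiplicities.

Here it comes from our main technical result, Theorem 3.4. This says that, after multiplication by an integer prime to $n$, a pseudo-coefficient on $G(F)$ can be assembled from characters of compact open subgroups that are projective at the primes dividing $n$. Such characters lift to virtual characters of the cover by Brauer's theorem.

In depth zero we use the description of pseudo-coefficients by cuspidal functions on finite reductive groups (cf. [Wal21]), and we control its denominators with Dress's theorem on the Burnside ring. To reach positive depth, one must tensor a whole depth-zero Euler–Poincaré complex with Heisenberg–Weil representations. The representations in Yu's construction [Yu01] are not compatible from one point of the building to the next, so they cannot be used for this. The sign character of Fintzen, Kaletha and Spice [FKS23] is what makes them compatible.

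The resulting equivalence of categories, Proposition 5.5.1, is not claimed as new. Such equivalences are due to Adler–Fintzen–Mishra–Ohara [AFMO24] and Dat–Fintzen [DF26], and the sign character is related to the $p$-adic Weil representation by Fintzen–Kaletha [FK26]. We include a proof of the exact form that we need.

## 2 Notation

Let $F$ be a finite extension of $\mathbb Q_p$ with $p$ odd. Let $O$ be its ring of integers, $\mathfrak p$ the maximal ideal, and $q=|O/\mathfrak p|$. Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on $O$.

Throughout, $G$ is a connected reductive $F$-group with anisotropic center. We assume that $G$ splits over a tame extension and that $p$ does not divide the order of its absolute Weyl group. Fix a Haar measure on $G(F)$.

For a reductive group $H$ we write $\mathcal B(H)$ for the enlarged building. For $x\in\mathcal B(H)$ we write $H_x$, $H_{x,t}$ and $H_{x,t+}$ for the stabilizer and the Moy–Prasad subgroups in $H(F)$. Fraktur letters denote Lie algebras.

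Representations are smooth and complex. We write $\Theta_\pi$ for the character of $\pi$ and $d(\pi)$ for the formal degree, and we put
$$\mathrm{EP}(\pi,\pi')=\sum_i(-1)^i\dim\mathrm{Ext}^i(\pi,\pi').$$
For a finite-dimensional virtual representation $\rho$ of a compact open subgroup $K$, let $f_\rho$ be $\mathrm{vol}(K)^{-1}\overline{\mathrm{tr}\,\rho}$, extended by zero. Then $\mathrm{tr}\,\pi(f_\rho)=\dim\mathrm{Hom}_K(\rho,\pi)$.

Let $n$ be prime to $p$. An element is *$n$-regular* if the closed subgroup that it generates is compact and of pro-order prime to $n$. The $n$-regular elements form an open and closed, conjugation-invariant subset $G_{n'}$ of $G(F)$. A virtual representation of a profinite group is *$n$-projective* if its character vanishes at every element that is not $n$-regular.

## 3 Statement of Theorem 3.4

**Definition 3.1.** Let $H$ be a reductive $F$-group. A divisor $n$ of $q-1$ is *$H$-admissible* if, for every $t\in H(F)$ of prime order dividing $n$, the center of $\mathrm{Cent}(t,H)$ contains a non-trivial split torus.

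**Lemma 3.2.** *A divisor $n$ of $q-1$ is $G$-admissible in each of the following cases.*

1. *$G$ is a symplectic, special orthogonal or unitary group, and $n$ is odd.*
2. *$G$ is semisimple, and $n$ is prime to the bad primes of $G$, to $|Z(G_{\rm sc})|$, and to the order of the image $\Delta$ of the Galois group in the automorphism group of the Dynkin diagram.*

*Proof.* Let $t$ have prime order $\ell\mid n$. Note that $\mu_\ell\subset F$.

(1) The natural module is the sum of the eigenspaces $V_\zeta$ of $t$, and $V_\zeta$ is in duality with $V_{\zeta^{-1}}$. Choose $\zeta\ne1$ with $V_\zeta\neq0$. The cocharacter acting by $z^{\pm1}$ on $V_{\zeta^{\pm1}}$, and trivially on the other eigenspaces, is central in $\mathrm{Cent}(t,G)$.

(2) Choose a maximal $F$-torus $T\ni t$, and view $t$ as a Galois-fixed element of $X_*(T)/\ell$. Let $R_t$ be the set of roots that are trivial on $t$, and let $W$ be the Weyl group. By the assumptions on $\ell$, the group $\mathrm{Cent}(t,G)$ is connected and $X^*(T)/\mathbb ZR_t$ has no $\ell$-torsion [SpS70, I.4 and II.4]. Hence the stabilizer $W_t$ of $t$ in $W$ is the Weyl group of $R_t$, and $t$ lifts to some $\lambda_0\in X_*(T)$ orthogonal to $R_t$.

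The stabilizer $\mathcal S$ of $t$ in $W\rtimes\Delta$ contains the image of the Galois group, and $[\mathcal S:W_t]$ divides $|\Delta|$. Thus $\lambda=\sum_{a\in\mathcal S/W_t}a\lambda_0$ is non-zero modulo $\ell$. It is fixed by $\mathcal S$, so it is defined over $F$ and central in $\mathrm{Cent}(t,G)$. ∎

From now on $n$ is $G$-admissible.

**Lemma 3.3.** *Every elliptic regular element of $G(F)$ is $n$-regular. Moreover, $n$ is $M$-admissible for every twisted Levi subgroup $M\subset G$.*

*Proof.* Suppose that $t$ has prime order dividing $n$ and lies in a twisted Levi subgroup $M$. A split torus in the center of $\mathrm{Cent}(t,G)$ commutes with $Z(M)^\circ$, so it lies in $M$. This proves the second claim. Taking for $M$ an elliptic maximal torus $T$, we see that $T(F)$ contains no such $t$. Since $T(F)$ is compact and has an open pro-$p$ subgroup, the first claim follows. ∎

**Theorem 3.4.** *Let $\pi$ be an irreducible representation of $G(F)$. There are a positive integer $N$ prime to $n$, compact open subgroups $K_1,\dots,K_m$, and $n$-projective virtual representations $\rho_j$ of $K_j$ such that*
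$$N\cdot\mathrm{EP}(\pi,\pi')=\sum_{j}\dim\mathrm{Hom}_{K_j}(\rho_j,\pi')$$
*for every irreducible representation $\pi'$ of $G(F)$.*

## 4 Applications of Theorem 3.4

Let $1\to\mu_n\to\tilde G\to G(F)\to1$ be any topological central extension by a cyclic group of order $n$, and fix a character $\xi$ of $\mu_n$. A representation of $\tilde G$ is *genuine* if $\mu_n$ acts through $\xi$. Test functions on $\tilde G$ transform under $\mu_n$ by $\xi^{-1}$. Traces and formal degrees are defined by integrating over $G(F)$.

### 4.1 Harmonic analysis on covers

For genuine class functions on the elliptic regular set, put
$$\langle\Theta,\Theta'\rangle=\sum_T\frac1{|N_{G(F)}(T)/T(F)|}\int_{T(F)}|D(\gamma)|\,\Theta(\tilde\gamma)\overline{\Theta'(\tilde\gamma)}\,d\gamma .$$
Here $T$ runs over the conjugacy classes of elliptic maximal tori, $\mathrm{vol}\,T(F)=1$, and $D$ is the Weyl discriminant. A test function is *cuspidal* if its non-elliptic regular orbital integrals vanish.

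We use the following known facts, both for $G(F)$ and for the genuine representations of $\tilde G$.

**Fact 4.1.1.**

1. *Irreducible characters are locally integrable functions, and are locally constant on the regular set.*
2. *If $f$ is cuspidal, then $f(1)=\sum_\pi d(\pi)\,\mathrm{tr}\,\pi(f)$, the sum being over the discrete series.*
3. *The discrete series characters are orthonormal for $\langle\ ,\ \rangle$. For each discrete series $\pi$ there is a cuspidal function $f_\pi$ whose elliptic regular orbital integrals are given by $\overline{\Theta_\pi}$.*

For $G(F)$ see [Kaz86]. For covers, (1) and the Plancherel formula, of which (2) is a special case, are in [Li12, §§2, 4]. Statement (3) follows as in [Art93, §§5–6] from the local trace formula [Li12, §5] and the trace Paley–Wiener theorem ([BDK86]; see [Li14, §3] for covers).

By the Weyl integration formula, $\mathrm{tr}\,\pi'(f_\pi)=\langle\Theta_{\pi'},\Theta_\pi\rangle$. Hence $f_\pi(1)=d(\pi)$.

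On $G(F)$ we take for $f_\pi$ the Euler–Poincaré function of [ScS97, III.4]. It is defined for every irreducible $\pi$ and is an integral combination of functions $f_\rho$. It is cuspidal, its elliptic regular orbital integrals are given by $\overline{\Theta_\pi}$, and $\mathrm{tr}\,\pi'(f_\pi)=\mathrm{EP}(\pi,\pi')$.

### 4.2 Integrality

Every $g\in G_{n'}$ has a unique $n$-regular lift $\dot g\in\tilde G$. The map $g\mapsto\dot g$ is continuous and commutes with conjugation. It is a homomorphism on every pro-$p$ subgroup.

For a function $\tilde f$ on $\tilde G$, put $\tilde f^\flat(g)=\tilde f(\dot g)$ for $g\in G_{n'}$, and $\tilde f^\flat(g)=0$ otherwise. For a test function $f$ on $G(F)$, let $f^\sharp$ be the test function on $\tilde G$ that is supported over $G_{n'}$ and satisfies $f^\sharp(\dot g)=f(g)$.

Both operations preserve cuspidality and the value at $1$. By Lemma 3.3 they also preserve elliptic regular orbital integrals. Therefore
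$$\mathrm{tr}\,\tilde\pi(f_\pi^\sharp)=\langle\Theta_{\tilde\pi}^\flat,\Theta_\pi\rangle,\qquad \mathrm{tr}\,\pi(f_{\tilde\pi}^\flat)=\langle\Theta_\pi,\Theta^\flat_{\tilde\pi}\rangle .\tag{4.2.1}$$

**Lemma 4.2.2.** *Let $\rho$ be a virtual representation of a compact open subgroup $K\subset G(F)$, and let $\tilde\pi$ be an irreducible genuine representation. Then $\mathrm{tr}\,\tilde\pi(f_\rho^\sharp)$ lies in $\mathbb Z[1/n]$. If $\rho$ is $n$-projective, it lies in $\mathbb Z$.*

*Proof.* Choose an open normal pro-$p$ subgroup $K'\subset K$ on which $\rho$ is trivial. Put $\Gamma=K/K'$ and $\tilde\Gamma=\tilde K/\dot K'$. Define a class function $\tilde\rho$ on $\tilde\Gamma$ by $\tilde\rho(\zeta\dot g)=\xi(\zeta)\,\mathrm{tr}\,\rho(g)$ for $n$-regular $g$ and $\zeta\in\mu_n$, and by zero elsewhere. The trace in question is the inner product of $\tilde\rho$ with the character of $\tilde\pi^{\dot K'}$.

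Suppose that $\rho$ is $n$-projective. We claim that $\tilde\rho$ is a virtual character. By Brauer's characterization of characters, it suffices to check this on nilpotent subgroups $E\supset\mu_n$. Write $E=E_1\times E_2$, where $|E_1|$ divides a power of $n$ and $|E_2|$ is prime to $n$.

The character of $\rho$ on $E/\mu_n$ is supported on $E_2$. It therefore equals $\mathrm{reg}_{E_1/\mu_n}\otimes\rho'$ for a class function $\rho'$ on $E_2$. Pairing with the characters $1\otimes\chi$ shows that $\rho'$ is a virtual character. Then $\tilde\rho|_E=\mathrm{Ind}_{\mu_n}^{E_1}\xi\otimes\rho'$, which proves the claim.

By the same criterion, a suitable power of $n$ times the indicator function of the $n$-regular elements of $\Gamma$ is a virtual character. Multiplying an arbitrary $\rho$ by it reduces the first assertion to the second. ∎

**Proposition 4.2.3.** *Let $\pi$ be an irreducible representation of $G(F)$ and $\tilde\pi$ an irreducible genuine representation of $\tilde G$. Then $\langle\Theta^\flat_{\tilde\pi},\Theta_\pi\rangle\in\mathbb Z$.*

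*Proof.* By (4.2.1) and Lemma 4.2.2, the pairing lies in $\mathbb Z[1/n]$.

With the notation of Theorem 3.4, the function $Nf_\pi-\sum_jf_{\rho_j}$ has trace zero in every irreducible representation of $G(F)$. It is therefore annihilated by every invariant distribution [Kaz86, Theorem 0]. One such distribution is $f\mapsto\mathrm{tr}\,\tilde\pi(f^\sharp)$. By Lemma 4.2.2 the pairing thus lies in $N^{-1}\mathbb Z$. Since $N$ is prime to $n$, it is an integer. ∎

### 4.3 The Shimura correspondence

**Proposition 4.3.1.** *There is a unique bijection $\tilde\pi\mapsto\tilde\pi^\flat$ from the genuine discrete series of $\tilde G$ to the discrete series of $G(F)$ such that $\Theta_{\tilde\pi}(\dot\gamma)=\Theta_{\tilde\pi^\flat}(\gamma)$ for all elliptic regular $\gamma$. It preserves formal degrees.*

*Proof.* Put $m(\tilde\pi,\pi)=\langle\Theta^\flat_{\tilde\pi},\Theta_\pi\rangle\in\mathbb Z$. Applying Fact 4.1.1(2) to $f_\pi^\sharp$ and to $f_{\tilde\pi}^\flat$ gives
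$$d(\pi)=\sum_{\tilde\pi}m(\tilde\pi,\pi)\,d(\tilde\pi),\qquad d(\tilde\pi)=\sum_\pi m(\tilde\pi,\pi)\,d(\pi).$$
Formal degrees are positive. Hence every discrete series on either side has a partner with $m(\tilde\pi,\pi)\ge1$.

The functions $\Theta^\flat_{\tilde\pi}$ and $\Theta_\pi$ are unit vectors. By the Cauchy–Schwarz inequality and local constancy, partners have equal characters on the elliptic regular set. By orthonormality the partner is unique, and $m$ vanishes on all other pairs. The displayed identities then give $d(\pi)=d(\tilde\pi)$. ∎

**Theorem 4.3.2.** *Let $G$ be as in §2, let $n$ be $G$-admissible, and let $\tilde G$ be an $n$-fold cover of $G(F)$. There is a unique bijection $\mathrm{Sh}$ from the genuine discrete series of $\tilde G$ to the discrete series of $G(F)$ such that*
$$\Theta_{\tilde\pi}(\tilde\gamma^{\,n})=\Theta_{\mathrm{Sh}(\tilde\pi)}(\gamma)$$
*for every elliptic regular $\gamma\in G(F)$ and every lift $\tilde\gamma$. It satisfies $d(\mathrm{Sh}(\tilde\pi))=d(\tilde\pi)$.*

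*Proof.* Since $\gamma$ is $n$-regular, $\gamma$ and $\gamma^n$ generate the same closed subgroup. So $\gamma^n$ is elliptic regular, and $\tilde\gamma^n$ is its canonical lift. With $\pi=\tilde\pi^\flat$, the left side therefore equals $\Theta_\pi(\gamma^n)$.

Choose $\nu\in\mathrm{Aut}(\mathbb C)$ that raises every root of unity of order prime to $n$ to the $n$-th power. For a small compact open subgroup $K'$ normalized by $\gamma$, the values $\Theta_\pi(\gamma)$ and $\Theta_\pi(\gamma^n)$ are the traces of $\gamma$ and $\gamma^n$ on $\pi^{K'}$. The eigenvalues of $\gamma$ on this space have order prime to $n$. Hence $\Theta_\pi(\gamma^n)=\Theta_{\nu\pi}(\gamma)$, where $\nu\pi$ is the conjugate of $\pi$ by $\nu$.

The Euler–Poincaré function of $\nu\pi$ satisfies $f_{\nu\pi}(1)=f_\pi(1)=d(\pi)$, because this value involves only dimensions and volumes. Also $\mathrm{EP}(\nu\pi,\nu\pi)=1$, and every $\mathrm{EP}(\nu\pi,\pi')$ is an integer. The argument of Proposition 4.3.1 now gives a unique discrete series $\pi'$ with $\Theta_{\pi'}=\Theta_{\nu\pi}$ on the elliptic regular set, and it shows that $d(\pi')=d(\pi)$.

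The map $\pi\mapsto\pi'$ is bijective, since $\nu^{-1}$ provides an inverse. We put $\mathrm{Sh}(\tilde\pi)=\pi'$. Uniqueness follows from orthonormality. ∎

**Remark 4.3.3.** Any parametrization of the discrete series of $G(F)$, and any formula for their formal degrees, now carries over to $\tilde G$. For example, let $G=\mathrm{Sp}_{2r}$ with $p>\max(2,r)$, and let $n$ be an odd divisor of $q-1$. By [Art13], the genuine discrete series of $\tilde G$ are then parametrized by pairs consisting of a discrete parameter $W_F\times\mathrm{SL}_2(\mathbb C)\to\mathrm{SO}_{2r+1}(\mathbb C)$ and a character of its component group.

## 5 Construction of the representations $\rho_j$ and proof of Theorem 3.4

We treat depth zero in §5.1. The reduction to that case occupies §§5.2–5.5.

### 5.1 Depth zero and the Burnside ring

Let $M$ be a connected reductive $F$-group with anisotropic center such that $n$ is $M$-admissible. Put $\Gamma_x=M_x/M_{x,0+}$. For a representation $\tau$ of $M(F)$, put $\tau_x=\tau^{M_{x,0+}}$.

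**Proposition 5.1.1.** *Let $\tau$ be irreducible of depth zero. There are a positive integer $N$ prime to $n$, finitely many points $x\in\mathcal B(M)$, and $n$-projective virtual representations $\sigma_x$ of $\Gamma_x$ such that*
$$N\cdot\mathrm{EP}(\tau,\tau')=\sum_x\dim\mathrm{Hom}_{\Gamma_x}(\sigma_x,\tau'_x)$$
*for all irreducible $\tau'$.*

Let $S\subset M$ be a maximal split torus, $\mathcal A$ its apartment, and $\mathfrak a=X_*(S)\otimes\mathbb R$. Let $\mathcal W$ be the group of affine transformations of $\mathcal A$ induced by $N_{M(F)}(S)$. It acts properly and contains a full lattice of translations.

Let $x\in\mathcal A$, and let $v\in\mathfrak a$ be small. We have subgroups
$$U_v=M_{x+v,0+}/M_{x,0+}\ \subset\ Q_v=M_{x+v}/M_{x,0+}\ \subset\ \Gamma_x .$$
Then $Q_v=\Gamma^v\ltimes U_v$, where $\Gamma^v$ is generated by the standard Levi factor of the parabolic subgroup $M_{x+v,0}/M_{x,0+}$ and by the representatives of $\mathcal W_{x+v}$. The group $\Gamma^v$ depends only on $\mathcal W_{x+v}$.

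In the rational Burnside ring of $\mathcal W_x$, let $B_x$ be the span of the classes $[\mathcal W_x/\mathcal W_{x+v}]$. We let $B_x$ act on rational combinations of characters of $\Gamma_x$ by
$$[\mathcal W_x/\mathcal W_{x+v}]\cdot\sigma=\mathrm{Ind}_{Q_v}^{\Gamma_x}\,\sigma^{U_v}.$$

**Lemma 5.1.2.** *This action is well defined. For $b\in B_x$ and $y=x+v$ we have $(b\cdot\sigma)^{U_v}=(b|_{\mathcal W_y})\cdot\sigma^{U_v}$.*

*Proof.* Suppose that $\mathcal W_{x+v}=\mathcal W_{x+v'}$. By Howlett–Lehrer [HL94], averaging over $U_v$ is an isomorphism $\sigma^{U_{v'}}\to\sigma^{U_v}$. It commutes with $\Gamma^v$. By Frobenius reciprocity, the induced character therefore depends only on $\mathcal W_{x+v}$.

For the second claim let $b=[\mathcal W_x/\mathcal W_{x+u}]$. The Bruhat decomposition and Mackey's formula give
$$(b\cdot\sigma)^{U_v}=\sum_{w\in\mathcal W_y\backslash\mathcal W_x/\mathcal W_{x+u}}\mathrm{Ind}_{Q_{v+\varepsilon wu}}^{Q_v}\,\sigma^{U_{wu+\varepsilon v}}$$
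for small generic $\varepsilon>0$. The vectors $wu+\varepsilon v$ and $v+\varepsilon wu$ have the same stabilizer $\mathcal W_y\cap\mathcal W_{x+wu}$. By the first paragraph we may replace the former by the latter. The result is $(b|_{\mathcal W_y})\cdot\sigma^{U_v}$. ∎

The *mark* of a $\mathcal W_x$-set at a subgroup $P$ is its number of $P$-fixed points. The marks of an element of $B_x$ depend only on $\mathfrak a^P$. By triangularity, every conjugation-invariant function of $\mathfrak a^P$ arises in this way. Let $b_x\in B_x$ be the element whose mark at $P$ is $1$ if $\mathfrak a^P=0$, and $0$ otherwise.

**Lemma 5.1.3.** *The coefficients of $b_x$ have denominators prime to $n$.*

*Proof.* Let $\ell\mid n$ be prime. For a subgroup $P$, let $P'$ be its smallest normal subgroup of $\ell$-power index. By Dress's theorem [Dre69, Yos83], an idempotent of the rational Burnside ring is $\ell$-integral if its marks at $P$ and $P'$ agree for all $P$. So we must show that $\mathfrak a^{P'}\ne0$ implies $\mathfrak a^P\ne0$.

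The $\ell$-group $P/P'$ fixes a non-zero vector in $X_*(S)^{P'}/\ell\subset X_*(S)/\ell$. Since $\mu_\ell\subset F$, this vector is an element $t\in S(F)$ of order $\ell$. It commutes with the representatives of $P$.

By admissibility there is a non-trivial $F$-cocharacter $\lambda$ of the center of $\mathrm{Cent}(t,M)$. It commutes with $S$, so it lies in $X_*(S)$, and it is fixed by $P$. ∎

**Lemma 5.1.4.** *For every representation $\sigma$ of $\Gamma_x$, the class function $b_x\cdot\sigma$ vanishes at the elements that are not $n$-regular.*

*Proof.* If $v\neq0$, then all marks of $b_x|_{\mathcal W_{x+v}}$ vanish. Hence $(b_x\cdot\sigma)^{U_v}=0$ by Lemma 5.1.2. By conjugation, the following holds for every $y\ne x$ near $x$ in $\mathcal B(M)$ and every $g\in M_y$: the sum of $b_x\cdot\sigma$ over the coset $gU$ is zero, where $U=M_{y,0+}/M_{x,0+}$.

Now let $g\in M_x$ be an element that is not $n$-regular. The closure of $\langle g\rangle$ contains an element $t$ of prime order dividing $n$. Choose $\lambda$ as in the previous proof. Then $g\in\mathrm{Cent}(t,M)\subset\mathrm{Cent}(\lambda,M)$.

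By [PY02, Theorem 1.9], the point $x$ lies in the building of $\mathrm{Cent}(t,M)^\circ$, and hence in that of $\mathrm{Cent}(\lambda,M)$. So the point $y=x+\varepsilon\lambda$ is defined for small $\varepsilon>0$, and it is fixed by $g$.

The group $U$ is a quotient of a compact subgroup of the unipotent radical attached to $\lambda$, on which $t$ has no non-trivial fixed point. As the order of $t$ is prime to $p$, it has none on $U$ either, and so neither does $g$. Thus $gU$ is a single $U$-conjugacy class in $\Gamma_x$, and $(b_x\cdot\sigma)(g)=0$. ∎

*Proof of Proposition 5.1.1.* Put $h(y)=\dim\mathrm{Hom}_{\Gamma_y}(\tau_y,\tau'_y)$. Let $\mathcal A'$ be the barycentric subdivision of $\mathcal A$. The Schneider–Stuhler resolution [ScS97, Lan21], taken on the barycentric subdivision of $\mathcal B(M)$, gives
$$\mathrm{EP}(\tau,\tau')=\sum_{\mathcal F\in\mathcal W\backslash\mathcal A'}(-1)^{\dim\mathcal F}h(\mathcal F),$$
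where $h(\mathcal F)$ is the value of $h$ on the open simplex $\mathcal F$.

For small $v$, the number $h(x+v)$ is the inner product of $[\mathcal W_x/\mathcal W_{x+v}]\cdot\tau_x$ with $\tau'_x$. It follows that $h(y)$ depends only on $\mathcal W_y$. Indeed, if $\mathcal W_y=\mathcal W_{y'}$, then all but finitely many points of the segment $[y,y']$ have this same stabilizer. By Lemma 5.1.2, $h$ takes equal values on the two sides of any point of the segment.

Thus $h$ defines a linear form on the span of the classes $[\mathcal W/\mathcal W_y]$. We claim that
$$\sum_{\mathcal F\in\mathcal W\backslash\mathcal A'}(-1)^{\dim\mathcal F}[\mathcal W/\mathcal W_{\mathcal F}]=\sum_{x\in\mathcal W\backslash\mathcal A}\mathcal W\times_{\mathcal W_x}b_x.\tag{5.1.5}$$
Only finitely many terms on the right are non-zero.

Let $P\subset\mathcal W$ be a finite subgroup with normalizer $\mathcal N$. For a $\mathcal W$-set $Z$ with finite stabilizers and finitely many orbits, put
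$$m_P(Z)=\sum_{z\in\mathcal N\backslash Z^P}|\mathcal N_z|^{-1}.$$
By triangularity, the forms $m_P$ separate linear combinations of such sets.

On the left side of (5.1.5), $m_P$ gives the orbifold Euler characteristic of $\mathcal N$ acting on the affine space $\mathcal A^P$. This is $|\mathcal N|^{-1}$ if $\mathcal A^P$ is a point. Otherwise it is $0$, because a subgroup of finite index in $\mathcal N$ acts freely with quotient a torus. By the definition of $b_x$, the right side gives the same value. This proves (5.1.5).

Applying $h$ to (5.1.5), we find that $\mathrm{EP}(\tau,\tau')$ is the sum of the inner products of $b_x\cdot\tau_x$ with $\tau'_x$. Let $N$ be a common denominator of the coefficients of the $b_x$, and put $\sigma_x=Nb_x\cdot\tau_x$. Lemmas 5.1.3 and 5.1.4 complete the proof. ∎

### 5.2 A mock exponential

We need a substitute for the exponential that does not depend on a point of the building. We use a quasi-logarithm, as in [BKV16].

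**Lemma 5.2.1.** *Let $H$ be a tame semisimple $F$-group such that $p$ is prime to the order of its Weyl group. There is a bijection $\lg:\bigcup_xH_{x,0+}\to\bigcup_x\mathfrak h_{x,0+}$, compatible with $F$-automorphisms and with tame base change, that has the following properties for $t,u>0$.*

1. *It maps $H_{x,t}$ onto $\mathfrak h_{x,t}$ and induces the Moy–Prasad isomorphism modulo depth $2t$.*
2. *If $g\in H_{x,t}$ and $h\in H_{x,u}$, then $\lg(gh)\equiv\lg g+\lg h$ modulo $\mathfrak h_{x,t+u}$.*
3. *If $g,h\in H_{x,t}$, then $\lg(gh)\equiv\lg g+\lg h+\frac12[\lg g,\lg h]$ modulo $\mathfrak h_{x,3t}$.*

*There is also an invariant symmetric form $\beta$ on $\mathfrak h$ for which $\mathfrak h_{x,t}$ and $\mathfrak h_{x,(-t)+}$ are dual with respect to $\psi$.*

*Proof.* The simply connected cover has degree prime to $p$, so it is bijective on the groups $H_{x,t}$. We may thus assume that $H$ is simply connected.

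For each simple factor of $H_{\bar F}$ choose a representation $\varrho$. In type $A$ take the sum of the standard representation and its dual. In types $B$, $C$, and $D_m$ with $m\geq5$, take the standard representation. In the other types take the adjoint representation. The class of $\varrho$ is stable under all automorphisms. By the assumption on $p$, its trace form $\beta$ is perfect on the Chevalley lattice over $\mathbb Z_p$.

Let $\mathrm{pr}$ be the orthogonal projection from $\mathrm{End}(\varrho)$ to the Lie algebra. Put
$$c(g)=\tfrac12\big(\varrho(g)-\varrho(g)^{-1}\big),\qquad \lg=\mathrm{pr}\circ c .$$
Both $\lg$ and $\beta$ are compatible with all automorphisms, so they descend to $F$.

Pass to a tame extension that splits a maximal torus whose building contains $x$. Filter $\mathrm{End}(\varrho)$ by the weight spaces of an admissible lattice, shifted by $x$. This filtration is multiplicative and is preserved by $\mathrm{pr}$.

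Let $g\in H_{x,t}$. Checking on root elements and on the torus, we see that $\varrho(g)=1+A$, where $A$ has depth at least $t$ and is congruent modulo depth $2t$ to the Moy–Prasad image of $g$. The series $c(g)=A-\frac12A^2+\cdots$ has coefficients in $\mathbb Z[1/2]$ and agrees with the logarithm to second order. This gives all the congruences. Bijectivity on $H_{x,t}$ follows by successive approximation.

Finally, an element of $\mathfrak h_{x,0+}\cap\mathfrak h_{y,0+}$ lies in $\mathfrak h_{x',0+}$ for all $x'\in[x,y]$. Its preimage in $H_{x',0+}$ is locally constant in $x'$. Hence $\lg$ is globally injective. ∎

Let $H$ now be reductive, with the same assumptions, and write $\mathrm e=\lg^{-1}$ for the map attached to $H_{\rm der}$. Let $H'\subset H$ be a tame twisted Levi subgroup, and let $\mathfrak v$ be the sum of the non-trivial weight spaces of $Z(H')^\circ$ in $\mathfrak h$.

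**Lemma 5.2.2.** *Let $x,y\in\mathcal B(H')$.*

1. *The map $(g',Y)\mapsto g'\mathrm e(Y)$ is a bijection $H'_{x,0+}\times\mathfrak v_{x,0+}\to H_{x,0+}$. For $t>0$, the subgroup $H'_{x,0+}H_{x,t}$ corresponds to the condition $Y\in\mathfrak v_{x,t}$.*
2. *If $Y\in\mathfrak v_{x,0+}$ and $Y'\in\mathfrak v_{y,0+}$ satisfy $H'(F)\mathrm e(Y)=H'(F)\mathrm e(Y')$, then $Y=Y'$.*

*Proof.* (1) We have $H_{x,t}=H'_{x,t}\,\mathrm e(\mathfrak v_{x,t})\,H_{x,t+}$, and $H_{x,t}/H_{x,t+}$ is central in $H_{x,0+}/H_{x,t+}$. So existence follows by successive approximation.

Suppose that $g'\mathrm e(Y)=\mathrm e(Y')$ with $g'\ne1$ of depth exactly $t$. Then $Y'-Y\equiv\lg g'$ modulo depth $t+$. The left side lies in $\mathfrak v$, while the right side is a non-zero class in $\mathfrak h'_{x,t}/\mathfrak h'_{x,t+}$. This contradiction gives uniqueness.

(2) After a tame extension, $H'$ is the common Levi factor of opposite parabolic subgroups, with unipotent radicals $U$ and $\bar U$. Write $\mathrm e(Y)\in H'u\bar u$ with $u\in U$ and $\bar u\in\bar U$. The elements $u$ and $\bar u$ are unique. By the Iwahori factorization they have positive depth at both $x$ and $y$, and hence at every $x'\in[x,y]$.

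By (1), for each such $x'$ there is a unique $Y_{x'}\in\mathfrak v_{x',0+}$ with $H'u\bar u=H'\mathrm e(Y_{x'})$. It is locally constant in $x'$, so $Y=Y_x=Y_y=Y'$. ∎

### 5.3 Heisenberg representations

Fix the positive-depth part of a datum of Kim and Yu [KY17]. It consists of tame twisted Levi subgroups $M=G^0\subset\dots\subset G^d=G$, real numbers $0<r_0<\dots<r_{d-1}$, and characters $\phi_i$ of $G^i(F)$. For $i<d$, the character $\phi_i$ is $G^{i+1}$-generic of depth $r_i$. Put $s_i=r_i/2$ and $\phi=\prod_i\phi_i|_{M(F)}$. By the assumption on $p$, each $\phi_i$ is trivial on the groups $(G^i_{\rm der})_{x,0+}$ [Kal19, §3.5].

Let $\mathrm e_i$, $\beta_i$ and $\mathfrak v_i$ be the objects of §5.2 for the pair $G^i\subset G^{i+1}$. Choose $X_i\in\mathfrak z(\mathfrak g^i)\cap\mathfrak g^{i+1}_{\rm der}$ such that $\phi_i=\psi(\beta_i(X_i,\lg(\cdot)))$ on $G^i_{x,r_i}\cap G^{i+1}_{\rm der}(F)$.

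By genericity, all eigenvalues of $\mathrm{ad}\,X_i$ on $\mathfrak v_i$ have valuation $-r_i$. Hence the forms $\beta_i(X_i,[Y,Y'])$ define an $M(F)$-invariant symplectic form $\langle\ ,\ \rangle$ on $\mathfrak v=\bigoplus_i\mathfrak v_i$. For $x\in\mathcal B(M)$, the lattices
$$\Lambda_x=\bigoplus_i(\mathfrak v_i)_{x,s_i},\qquad\Lambda_x^+=\bigoplus_i(\mathfrak v_i)_{x,s_i+}$$
are dual to each other.

Let $\Omega$ be the smooth Heisenberg representation of $\mathfrak v$ [MVW87, Chapitre 2]. It is given by operators satisfying
$$\Omega(Y)\Omega(Y')=\psi(\tfrac12\langle Y,Y'\rangle)\,\Omega(Y+Y').$$
The space $\Omega_x$ of $\Lambda_x^+$-fixed vectors is the Heisenberg representation of the finite symplectic space $\Lambda_x/\Lambda_x^+$. Let $\mathrm{pr}_x:\Omega\to\Omega_x$ be the averaging projection.

Put $J_x=M_{x,0+}G^1_{x,s_0}\cdots G^d_{x,s_{d-1}}$, and define $J_x^+$ in the same way with $s_i+$ in place of $s_i$. For $Y=\sum Y_i$ put $\mathbf e(Y)=\mathrm e_0(Y_0)\cdots\mathrm e_{d-1}(Y_{d-1})$. Repeated use of Lemma 5.2.2 gives $J_x=M_{x,0+}\mathbf e(\Lambda_x)$, together with
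$$M(F)\mathbf e(Y)=M(F)\mathbf e(Y')\ \Longrightarrow\ Y=Y'\qquad(Y\in\Lambda_x,\ Y'\in\Lambda_y).\tag{5.3.1}$$

**Lemma 5.3.2.** *The formula $\kappa_x(m\,\mathbf e(Y))=\phi(m)\Omega(Y)$, for $m\in M_{x,0+}$ and $Y\in\Lambda_x$, defines an irreducible representation of $J_x$ on $\Omega_x$. It is the unique irreducible representation that contains Yu's character $\hat\phi_x$ of $J_x^+$.*

*Proof.* Let $J^{i+1}$ be Yu's group $(G^i,G^{i+1})(F)_{x,(r_i,s_i)}$. Its elements have the form $z\,\mathrm e_i(Y'+Y)$, where $z\in Z(G^{i+1})^\circ(F)_{r_i}$, $Y'\in\mathfrak g^i_{x,r_i}\cap\mathfrak g^{i+1}_{\rm der}$ and $Y\in(\mathfrak v_i)_{x,s_i}$. Let such an element act on the $i$-th tensor factor of $\Omega_x$ by
$$\phi_i(z)\,\psi(\beta_i(X_i,Y'))\,\Omega(Y).$$
This is a representation by Lemma 5.2.1(3), since $3s_i>r_i$. It is invariant under conjugation by $G^i_{x,0+}$. It is given by $\phi_i$ on $G^i_{x,r_i}$, and it is trivial on $G^{i+1}_{x,r_i+}$.

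As in [Yu01, §4], it therefore extends to $J_x$, with $J_x\cap G^i(F)$ acting by $\phi_i$ and the groups $J^k$ for $k>i+1$ acting trivially. The tensor product of these extensions with $\phi_d$ is given by the stated formula, and its restriction to $J_x^+$ is a multiple of $\hat\phi_x$. It is irreducible, of dimension $[J_x:J_x^+]^{1/2}$, which implies the uniqueness. ∎

The next lemma is a two-point version of [Yu01, Theorem 9.4].

**Lemma 5.3.3.** *Let $x,y\in\mathcal B(M)$ and $g\in G(F)$. If $\hat\phi_x$ and ${}^g\hat\phi_y$ agree on $J_x^+\cap{}^gJ_y^+$, then $g\in J_xM(F)J_y$.*

*Proof.* The hypothesis depends only on $J_xgJ_y$. By descending induction it suffices to move an element $g\in G^{i+1}(F)$ into $G^i(F)$. We drop the index $i$ from $X_i,r_i,s_i,\beta_i,\mathrm e_i,\mathfrak v_i$, and we put $\mathfrak h'=\mathfrak g^i\cap\mathfrak g^{i+1}_{\rm der}$.

For $Y$ in the lattice $\mathfrak j_x=\mathfrak h'_{x,r}\oplus\mathfrak v_{x,s+}$, we have $\hat\phi_x(\mathrm e(Y))=\psi(\beta(X,Y))$. Hence $X-\mathrm{Ad}(g)X$ lies in the dual of $\mathfrak j_x\cap\mathrm{Ad}(g)\mathfrak j_y$. In other words, $X+\mathfrak j_x^\perp$ meets $\mathrm{Ad}(g)(X+\mathfrak j_y^\perp)$, where $\mathfrak j_x^\perp=\mathfrak h'_{x,(-r)+}\oplus\mathfrak v_{x,-s}$.

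The map $\mathrm{ad}\,X$ takes $\mathfrak v_{x,t}$ onto $\mathfrak v_{x,t-r}$. By successive approximation, every element of $X+\mathfrak j_x^\perp$ is therefore $G^{i+1}_{x,s}$-conjugate into $X+\mathfrak h'_{x,(-r)+}$ [Yu01, Lemma 8.6]. After changing $g$ within its double coset, we get
$$X+Z=\mathrm{Ad}(g)(X+Z'),\qquad Z\in\mathfrak h'_{x,(-r)+},\quad Z'\in\mathfrak h'_{y,(-r)+}.$$

For both $\mathrm{ad}(X+Z)$ and $\mathrm{ad}(X+Z')$, the sum of the generalized eigenspaces in $\mathfrak g^{i+1}$ with eigenvalue of valuation greater than $-r$ is $\mathfrak g^i$. So $g$ normalizes $G^i$. Projecting to $\mathfrak z(\mathfrak g^i)$, we find that $\mathrm{Ad}(g)X\equiv X$ modulo depth $(-r)+$. Yu's condition GE2 now gives $g\in G^i(F)$. ∎

### 5.4 The twist

In §§5.4–5.5 we assume that $Z(M)$ is anisotropic. A *lift* of $m\in M(F)$ is an operator $A\in\mathrm{GL}(\Omega)$ such that $A\,\Omega(Y)A^{-1}=\Omega(\mathrm{Ad}(m)Y)$ for all $Y$. Lifts exist and are unique up to scalars.

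For $m\in M_x$, let $\omega_x(m)$ be the unique lift that acts on $\Omega_x$ through Gérardin's Weil representation of $\mathrm{Sp}_{\mathbb F_p}(\Lambda_x/\Lambda_x^+)$ [Gér77]. Then $\omega_x$ is a homomorphism on $M_x$.

If $y$ is near enough to $x$, then
$$M_y\subset M_x,\qquad M_{x,0+}\subset M_{y,0+},\qquad\Lambda_x^+\subset\Lambda_y^+\subset\Lambda_y\subset\Lambda_x.$$
For $m\in M_y$, let $\delta(m)$ be the quadratic symbol of the $\mathbb F_p$-determinant of $m$ on $\Lambda_y^+/\Lambda_x^+$. We use two results of Fintzen, Kaletha and Spice.

- By the corrected form of Gérardin's theorem [FKS23, Lemma 4.1.8], we have $\omega_x=\delta\cdot\omega_y$ on $M_y$.
- By [FKS23, Theorem 3.4 and Lemma 4.1.2], applied to each pair $G^i\subset G^{i+1}$, there are characters $\epsilon_x:M_x/M_{x,0+}\to\{\pm1\}$ such that $\epsilon_{mx}={}^m\epsilon_x$ for $m\in M(F)$, and such that $\epsilon_y=\delta\cdot\epsilon_x$ on $M_y$ for $y$ near $x$.

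**Proposition 5.4.1.** *There is a homomorphism $\varsigma:M(F)\to\mathrm{GL}(\Omega)$ such that each $\varsigma(m)$ is a lift of $m$, and such that $\varsigma=\phi\,\epsilon_x\,\omega_x$ on $M_{x,0}$ for every $x\in\mathcal B(M)$.*

*Proof.* Put $\varsigma_x=\phi\,\epsilon_x\,\omega_x$. The two signs $\delta$ cancel, so $\varsigma_x=\varsigma_y$ on $M_y$ for $y$ near $x$. An element that fixes two points fixes the segment between them. Hence $\varsigma_x=\varsigma_y$ on $M_x\cap M_y$ for all $x$ and $y$. Moreover, $\varsigma_{mx}(mgm^{-1})=A\varsigma_x(g)A^{-1}$ for every lift $A$ of $m$.

Let $C$ be an alcove, with barycenter $x_0$, and let $M^{\rm aff}$ be the subgroup generated by the parahoric subgroups. Since the building is simply connected, $M^{\rm aff}$ is the amalgam of the groups $M_{x,0}$ for $x\in\bar C$. So the $\varsigma_x$ define a homomorphism on $M^{\rm aff}$. It is equivariant for conjugation by $M_{x_0}$, and it agrees with $\varsigma_{x_0}$ on $M^{\rm aff}\cap M_{x_0}=M_{x_0,0}$.

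It therefore extends to $M(F)=M^{\rm aff}M_{x_0}$. The formula for arbitrary $x$ follows by conjugation. ∎

Since $\mathbf e$ is equivariant, $\varsigma(m)$ carries $(\Omega_x,\kappa_x)$ to $(\Omega_{mx},\kappa_{mx})$. Also, $M_{x,0+}$ acts on $\Omega_x$ through $\phi$. So $\varsigma$ extends $\kappa_x$ to the compact open subgroup $K_x=M_xJ_x$, and $K_x/J_x=\Gamma_x$.

On $M_{x,0}J_x$, this extension is Yu's Heisenberg–Weil representation twisted by $\epsilon_x$. Indeed, both extend the same irreducible representation of $J_x$, so they differ by a character. Their traces agree on $M_{x,0}$, and the trace of a Weil representation is nowhere zero, so this character is trivial.

### 5.5 Reduction to depth zero

For a representation $V$ of $G(F)$, put $D_x(V)=\mathrm{Hom}_{J_x}(\Omega_x,V)$. An element $m\in M(F)$ maps $D_x(V)$ to $D_{mx}(V)$ by $f\mapsto m\circ f\circ\varsigma(m)^{-1}$. The group $M_{x,0+}$ acts trivially on $D_x(V)$.

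**Proposition 5.5.1.** *There is an exact functor $\mathcal D$ from representations of $G(F)$ to depth-zero representations of $M(F)$, with natural $M_x$-equivariant isomorphisms $(\mathcal DV)_x\cong D_x(V)$. The category of representations of $G(F)$ is a product $\mathcal R\times\mathcal R'$, where $\mathcal D$ vanishes on $\mathcal R'$ and is an equivalence on $\mathcal R$.*

*Proof.* *Step 1: nearby points.* Let $y$ be near $x$. Then $J_y\subset P:=M_{y,0+}J_x$. By the formula of Lemma 5.3.2, the subgroup $J_y$ acts on $\Omega_y\subset\Omega_x$ through $\kappa_y$. The resulting map $\mathrm{Ind}_{J_y}^P\Omega_y\to\Omega_x$ is surjective, because $\Omega_x$ is irreducible. It is bijective, because
$$[P:J_y]\le[\Lambda_x:\Lambda_y]=\dim\Omega_x/\dim\Omega_y.$$
Hence restriction to $\Omega_y$ is an isomorphism $D_x(V)^{M_{y,0+}}\to D_y(V)$.

*Step 2: the functor.* Let $\mathcal F$ be a facet of $\mathcal B(M)$. By Step 1, the spaces $D_x(V)^{M_{\mathcal F,0+}}$ for $x\in\bar{\mathcal F}$ form a local system on the convex set $\bar{\mathcal F}$. Let $D_{\mathcal F}$ be its space of global sections.

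For every face $\mathcal F'$ of $\mathcal F$, restriction identifies $D_{\mathcal F}$ with $D_{\mathcal F'}^{M_{\mathcal F,0+}}$. By [Lan21], the functor $\tau\mapsto(\tau^{M_{\mathcal F,0+}})_{\mathcal F}$ is an equivalence from depth-zero representations to the $M(F)$-equivariant coefficient systems with this property. This defines $\mathcal D$. It is exact and commutes with direct sums.

*Step 3: generators.* Let $P_x$ be the compact induction of $\kappa_x$ from $J_x$ to $G(F)$, and let $I_x=C_c^\infty(M_{x,0+}\backslash M(F))$. We show that $\mathcal DP_x\cong I_x$.

The space $D_y(P_x)$ consists of the compactly supported functions $k:G(F)\to\mathrm{Hom}(\Omega_y,\Omega_x)$ that satisfy $k(jgj')=\kappa_x(j)k(g)\kappa_y(j')$. By Lemma 5.3.3 they are supported on $J_xM(F)J_y$.

For $m\in M(F)$, the map $k(m)\varsigma(m)^{-1}:\Omega_{my}\to\Omega_x$ commutes with $\Omega(Y)$ for all $Y\in\Lambda_x\cap\Lambda_{my}$. The image of this intersection in $\Lambda_x/\Lambda_x^+\oplus\Lambda_{my}/\Lambda_{my}^+$ is Lagrangian for the difference of the two forms. So the space of such maps is one-dimensional.

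This space is spanned by $\mathrm{pr}_x$. Indeed, $\mathrm{pr}_x\mathrm{pr}_{my}$ is the operator attached to a function on $\mathfrak v$ that is positive at $0$, and $\Omega$ is faithful on the twisted convolution algebra of $\mathfrak v$. Thus
$$k(m)=F_k(m)\,\mathrm{pr}_x\,\varsigma(m)|_{\Omega_y}$$
for a unique function $F_k\in I_x^{M_{y,0+}}$, and $F_k$ determines $k$.

Conversely, suppose that $u\,\mathbf e(Y)\,m=m'\,u'\,\mathbf e(Y')$, where $u\,\mathbf e(Y)\in J_x$, $u'\mathbf e(Y')\in J_y$, and $m,m'\in M(F)$. By (5.3.1) we have $Y=\mathrm{Ad}(m)Y'$, and hence $um=m'u'$. The projection $\mathrm{pr}_x$ commutes with $\varsigma(u)$ and with $\Omega(Y)$. It follows that every element of $I_x^{M_{y,0+}}$ defines a function $k$ by the displayed formula.

The bijections $k\mapsto F_k$ are $M(F)$-equivariant and compatible with the restriction maps of Step 1. So $\mathcal DP_x\cong I_x$. The tautological element of $D_x(P_x)$ corresponds to the indicator function of $M_{x,0+}$. Consequently, for every $V$, the functor $\mathcal D$ induces a bijection
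$$\mathrm{Hom}(P_x,V)\longrightarrow\mathrm{Hom}(\mathcal DP_x,\mathcal DV)=D_x(V).$$

*Step 4: the decomposition.* In each facet of $\mathcal B(M)$ choose a point $y$ that is generic in the sense of [KY17, §3]. Let $\sigma$ be an irreducible cuspidal representation of $M_{y,0}/M_{y,0+}$. By the end of §5.4, $(M_{y,0}J_y,\sigma\otimes\kappa_y)$ is the pair that Kim and Yu attach to the cuspidal representation $\sigma\epsilon_y$. It is therefore a type for a finite set of Bernstein blocks ([KY17, Theorem 7.5], with [Fin21b]).

Let $\mathcal R$ be the product of all the blocks so obtained, and let $\mathcal R'$ be the product of the others. A representation $V$ contains $\sigma\otimes\kappa_y$ if and only if $\mathcal DV$ contains $\sigma$. Every non-zero depth-zero representation contains some such $\sigma$. Hence $\mathcal DV=0$ if and only if $V\in\mathcal R'$.

It follows that the $P_x$ lie in $\mathcal R$, and they generate it. The $I_x$ generate the depth-zero category. By Step 3 and exactness, $\mathcal D$ is an equivalence on $\mathcal R$. ∎

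### 5.6 Proof of Theorem 3.4

By [Fin21a, Theorem 7.12], the representation $\pi$ contains a Kim–Yu type $(K,\rho)$. Use its datum in §5.3. Then $\pi$ contains $\hat\phi_x$ for some $x\in\mathcal B(M)$.

Suppose first that the maximal split torus $A$ of $Z(M)$ is non-trivial. Then $L=\mathrm{Cent}(A,G)$ is a proper Levi subgroup containing $M$. By [KY17, Theorem 7.5] and [BK98, 8.5], the pair $(K,\rho)$ is a cover of a type in $L(F)$. By Lemma 5.3.3, its Hecke algebra is supported on $KL(F)K$. Hence $\pi$ is parabolically induced from $L(F)$ [BK98, 7.2 and 8.4]. Its character vanishes on the elliptic regular set, so $\mathrm{EP}(\pi,\pi')=0$ for all $\pi'$, and we take the empty sum.

Now suppose that $Z(M)$ is anisotropic. By Lemma 5.3.2 we have $D_x(\pi)\ne0$. So $\pi$ lies in $\mathcal R$, and $\mathcal D\pi$ is irreducible of depth zero. By Lemma 3.3 we may apply Proposition 5.1.1 to $\mathcal D\pi$, obtaining $N$ and the $\sigma_x$. For every irreducible $\pi'$, Proposition 5.5.1 gives
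$$N\cdot\mathrm{EP}(\pi,\pi')=N\cdot\mathrm{EP}(\mathcal D\pi,\mathcal D\pi')=\sum_x\dim\mathrm{Hom}_{\Gamma_x}(\sigma_x,D_x(\pi'))=\sum_x\dim\mathrm{Hom}_{K_x}(\sigma_x\otimes\kappa_x,\pi').$$
Since $J_x$ is a pro-$p$ group, an element of $K_x$ is $n$-regular if and only if its image in $\Gamma_x$ is. Thus each $\sigma_x\otimes\kappa_x$ is $n$-projective. ∎
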